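\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Sharp Deviation Exponents in the Circular Law]{Sharp Deviation Exponents in the Circular Law via Plurisubharmonic Log-Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how unlikely it is that the spectrum of a non-Hermitian random matrix misses the Circular Law by a given amount. For i.i.d.\ complex entries with a smooth density, the Kolmogorov distance over balls in the bulk exceeds $t$ with probability $\exp(-n^{2+o(1)}t^3)$, for all $t$ between $n^{-1/2+\eps}$ and a constant. For Lipschitz test functions in the bulk we obtain the sub-Gaussian bound $\exp(-n^{2-\eps}t^2)$ known for Coulomb gases. We also show that the Jancovici--Lebowitz--Manificat exponents for charge fluctuations above the perimeter scale, and the exponent of the hole probability, are universal on all polynomial scales up to the macroscopic one.
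\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an $n\times n$ matrix with i.i.d.\ centered entries of variance one, and let $\mu_n=\frac1n\sum_j\delta_{\lambda_j}$ be the empirical distribution of the eigenvalues of $X/\sqrt n$. By the Circular Law \cite{Gin,Gir,Bai,GT,TV}, $\mu_n$ converges to the uniform distribution $\mu_\infty$ on $B_1(0)$. G\"otze and Jalowy \cite{GJ} combined a smoothing inequality with Local Circular Laws to show that $|\mu_n(B)-\mu_\infty(B)|\le n^{-1/2+\eps}$ for all balls $B$ at once. This holds with overwhelming probability (w.o.p.), that is, with probability $1-O(n^{-Q})$ for every $Q$.

Our subject is the probability of a deviation of any given size above this threshold. Fix $\kappa\in(0,1)$ and consider the bulk distances
\[
D_n^\circ=\sup_{B_r(z)\subseteq B_{1-\kappa}(0)}|(\mu_n-\mu_\infty)(B_r(z))|,\qquad
W_n^\circ=\sup_f|\mu_n(f)-\mu_\infty(f)|,
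\]
where $f$ runs over the $1$-Lipschitz functions vanishing outside $B_{1-\kappa}(0)$.

The Ginibre ensemble, whose eigenvalues form a Coulomb gas, tells us what to expect. Chafa\"\i, Hardy and Ma\"\i da \cite{CHM} proved that its Wasserstein distance to $\mu_\infty$ exceeds $t\ge C\sqrt{\log n/n}$ with probability at most $e^{-cn^2t^2}$. For a ball $B$ that contains $R^2$ eigenvalues on average, the law of Jancovici, Lebowitz and Manificat \cite{JLM}, see also \cite{FL}, reads
\begin{equation}\label{eq:JLM}
-\log\P\big(|n\mu_n(B)-R^2|\ge R^\alpha\big)=R^{\varphi(\alpha)+o(1)},\qquad
\varphi(\alpha)=\begin{cases}2\alpha-1,&\frac12<\alpha\le1,\\3\alpha-2,&1\le\alpha\le2,\\2\alpha,&\alpha\ge2.\end{cases}
\end{equation}
Both statements express that the cost of a deviation is \emph{extensive}. Disturbing one cell of diameter $t$ costs $(nt^2)^2$, and the costs of different cells add up. An excess $t$ in a macroscopic ball involves $t^{-1}$ cells along its boundary, which gives $n^2t^3$. A Wasserstein distance $t$ involves $t^{-2}$ cells, which gives $n^2t^2$. We prove this additivity for non-Gaussian entries, where no joint eigenvalue density is known.

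We work with logarithmic potentials and Hermitization. For $B\in\C^{n\times n}$ and $\eta>0$ put
\[
\widehat B=\begin{bmatrix}0&B\\B^*&0\end{bmatrix},\qquad G=(\widehat B-i\eta)^{-1},\qquad \Phi(B,\eta)=\log\det(B^*B+\eta^2),
\]
and $m(B,\eta)=\frac1{2n}\Im\Tr G=\frac1{2n}\partial_\eta\Phi$. Our regularized potential is
\begin{equation}\label{eq:Psi}
\Psi_s(B)=\max_{\eta\ge1/n}\big(\Phi(B,\eta)-n\eta^2/s\big).
\end{equation}
Up to the cutoff, this is the formula for the log-determinant of $B$ plus a free circular element of variance $s$, see \cite{Zho}. Since $e^{\Phi}$ is a sum of squared moduli of polynomials in $B$, the function $\Psi_s$ is continuous and plurisubharmonic. We count tiny singular values by $\mathcal N(B)=\Tr(1+n^2B^*B)^{-1}$.

\begin{definition}
$X$ satisfies \emph{condition (S)} if its entries are i.i.d.\ with $\E X_{ij}=0$ and $\E|X_{ij}|^2=1$, their law satisfies a logarithmic Sobolev inequality, and it has a density $e^{-V}$ on $\C$, where $V$ is smooth with bounded derivatives of each order $\ge2$.
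\end{definition}

For instance, any bounded variable plus an arbitrarily small fixed multiple of a complex Gaussian satisfies (S) after normalization \cite{BGMZ}. No moment matching is assumed.

Throughout, $\Omega=B_{1-\kappa/2}(0)$ and $n$ is large. The constants in $\lesssim$ and $\asymp$ may depend on $\kappa$, on fixed exponents and on the entry law. The only local law we use is the following, and we need it only for $\eta$ larger than a small negative power of $n$.

\begin{proposition}[{\cite[Theorem 5.2]{AEK}}]\label{prop:AEK}
Let $\sqrt nA$ have i.i.d.\ centered entries of variance $v\in[\frac12,1]$, with all moments bounded uniformly in $n$. Let $m_0>0$ solve $m_0=(\eta+vm_0)/(|z|^2+(\eta+vm_0)^2)$. For every $\xi>0$, uniformly in $|z|\le(1-\xi)\sqrt v$, w.o.p.
\[
|m(A-z,\eta)-m_0|\le\frac{n^\xi}{n\eta(1+\eta)}\qquad\text{for all }\eta\in[n^{-1+\xi},n^{10}].
\]
\end{proposition}

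\section{Main Results}

\subsection{Smoothing Inequality}
By a \emph{potential} we mean a subharmonic function $u$ on $\C$ whose measure $\nu=\Delta u/4\pi$ has mass $n$. Examples are $\log|\det(B-z)|^2$ and $\Psi_s(B-z)$. We write $u_\infty$ for the potential of $n\mu_\infty$ that equals $n(|z|^2-1)$ on the unit disc.

Under a large deviation, the difference of two potentials is too big to be estimated in absolute value as in \cite{GJ}. We only estimate its nonlinear part along a complex line of matrices.

\begin{definition}
A potential $u$ is \emph{linked to $u'$ with error $h$} if there is a continuous plurisubharmonic $\Theta$ on $\C^2$ such that every $\Theta(\zeta,\cdot)$ is a potential, $\Theta(1,\cdot)=u'$, and for a.e.\ $z\in\Omega$ there is $\lambda(z)\in\C$ with
\[
|\Theta(\zeta,z)-u(z)-\Re(\zeta\lambda(z))|\le h(z)\qquad\text{for all }|\zeta|\le1.
\]
A pair $(f,\phi)$ of smooth real functions, both constant outside a compact subset of $\Omega$, is \emph{$\tau$-admissible} if $\max(\tau|\nabla f|,\tau^2|\Delta f|,\tau^2|\Delta\phi|)\le\phi\le1$.
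\end{definition}

\begin{theorem}\label{thm:smooth}
Let $u$ be linked to $u'$ with error $h$, and let $\nu,\nu'$ be their measures. For every $\tau$-admissible pair,
\[
|\nu'(f)-\nu(f)|\lesssim\mathsf e+\sqrt{\mathsf e\,\nu(\phi)},\qquad\text{where }\mathsf e=\tau^{-2}\int_\Omega\phi h\,dz.
\]
\end{theorem}

Nothing is assumed about the size or the regularity of the slope $\lambda$.

\subsection{Deviation Inequalities}
For $D\subseteq\C$ let $D^{+r}=\{z:\dist(z,D)\le r\}$ and $D^{-r}=\{z:\dist(z,D^c)>r\}$. Our main theorem says that displacing $k$ eigenvalues by a distance $r$ costs at least $knr^2$, up to a factor $n^\eps$, wherever in the bulk they are located.

\begin{theorem}\label{thm:main}
Assume (S) and let $\eps>0$. For $n\ge n_0$ and every $H\ge1$, with probability at least $1-e^{-H}$,
\[
\mu_\infty(D^{-r})-\frac{n^\eps H}{n^2r^2}\le\mu_n(D)\le\mu_\infty(D^{+r})+\frac{n^\eps H}{n^2r^2}
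\]
holds simultaneously for all Borel sets $D\subseteq B_{1-\kappa}(0)$ and all $r\in[n^{-1/2+\eps},\kappa/2]$.
\end{theorem}

For balls this identifies the tail of the Kolmogorov distance.

\begin{theorem}\label{thm:kolm}
Assume (S). There are $c,C>0$ such that for every $\eps>0$, $n\ge n_0$ and $n^{-1/2+\eps}\le t\le c$,
\[
\exp(-Cn^2t^3\log^2n)\le\P(D_n^\circ\ge t)\le\exp(-n^{2-\eps}t^3).
\]
\end{theorem}

The same method extends the Coulomb gas inequality of \cite{CHM} to independent entries, in the bulk.

\begin{theorem}\label{thm:lip}
Assume (S). For every $\eps>0$, $n\ge n_0$ and $n^{-1/2+\eps}\le t\le1$,
\[
\P(W_n^\circ\ge t)\le\exp(-n^{2-\eps}t^2).
\]
\end{theorem}

\subsection{Discussion}
For Hermitian matrices, bounds like Theorem \ref{thm:lip} follow from concentration of measure \cite{GZ}. As pointed out in \cite{CHM}, that route is closed here even for Gaussian entries, because the eigenvalues are not Lipschitz functions of the matrix. The large deviation principle \cite{BZ} and the inequalities of \cite{CHM} rest on an explicit joint density. The law \eqref{eq:JLM} also holds for zeros of the Gaussian entire function \cite{NSV}.

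For general entries, Local Circular Laws \cite{BYY,AEK} and the rate in \cite{GJ} hold with overwhelming probability, but do not identify tail exponents. Recent work treats the variance of eigenvalue counts \cite{CEK,LR} and large deviations of the spectral radius \cite{Han}. Our additivity reflects the near orthogonality of the singular vectors of $X/\sqrt n-z$ at different $z$, proved w.o.p.\ in \cite{CES,CEX,CEK}. Those results cannot be applied directly, since we work on events of probability as small as $\exp(-n^{2-\eps})$.

The proof has two parts. In Section \ref{sec:reg} we use Marton's coupling \cite{Mar} to write the matrix, conditioned on a rare event, as a typical Brownian path plus a sequence of perturbations. For each $z$ we remove a part of small rank from each perturbation. Orthogonality survives for the resulting $z$-dependent matrices, and it bounds the total removed rank in turn. The resolvent flow used there is the method of characteristics, as in \cite{CES,CEX}.

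In Section \ref{sec:small} we treat the tiny singular values, which on our events may be numerous and exponentially small. Instead of bounding them from below, we bound the Dirichlet energy of their contribution. This uses a many-point version of the relation between condition numbers and area that underlies \cite{BKMS}.

We do not cover real or discrete entries, the spectral edge, or the range $\alpha\le1$ of \eqref{eq:JLM}. Our results are sharp on the level of exponents, not of constants.

\subsection{Application to Charge Fluctuations}

\begin{theorem}\label{thm:JLM}
Assume (S). There are $c,C>0$ such that the following holds for every $\eps>0$ and $n\ge n_0$. Let $B=B_{R/\sqrt n}(z_0)\subseteq B_{1-\kappa}(0)$ with $R\ge1$. If $n^\eps R\le M\le cn$, then
\[
n^{-\eps}\frac{M^3}{R^2+M}\le-\log\P\big(|n\mu_n(B)-R^2|\ge M\big)\le C\frac{M^3}{R^2+M}\log^2n.
\]
If $R\ge n^\eps$, then $n^{-\eps}R^4\le-\log\P(\mu_n(B)=0)\le CR^4\log n$.
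\end{theorem}

With $M=R^\alpha$, this is \eqref{eq:JLM} for every $\alpha>1$ with $R^\alpha\le cn$, and for every $R$ between a small power of $n$ and the macroscopic size $\asymp\sqrt n$.

\section{Proof of the Smoothing Inequality}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $\chi$ be a smooth radial probability density supported in the unit disc. Put
\[
b(z)=-\int\partial_\zeta\chi(\zeta)\,\Theta(\zeta,z)\,d\zeta,\qquad\bar u(z)=\int\chi(\zeta)\Theta(\zeta,z)\,d\zeta.
\]
On $\Omega$ we have $2b=\lambda+O(h)$, hence $u'-u=2\Re b+O(h)$. Also $|\bar u-u|\le h$. All masses equal $n$, so constants in test functions do not matter. If $\bar\nu$ is the measure of $\bar u$, we get
\[
|\nu'(f)-\nu(f)|\lesssim\mathsf e+\Big|\int b\,\Delta f\Big|,\qquad\bar\nu(\phi)\le\nu(\phi)+\mathsf e.
\]
The Levi form of $\Theta$ is a positive semidefinite matrix of measures. Choose $\psi\in C_c^\infty(\Omega)$ with $0\le\psi\le1$ and $\psi=1$ on the support of $\nabla f$. Integration by parts and Cauchy--Schwarz give
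\[
\Big|\int b\,\Delta f\Big|=4\Big|\iint\chi\,\partial_zf\;\partial_\zeta\bar\partial_z\Theta\Big|
\lesssim\frac1\tau\Big(\iint\chi\phi\psi\;\partial_\zeta\bar\partial_\zeta\Theta\Big)^{1/2}\Big(\iint\chi\phi\;\partial_z\bar\partial_z\Theta\Big)^{1/2}.
\]
The last integral equals $\pi\bar\nu(\phi)$. In the one before it, move $\partial_\zeta\bar\partial_\zeta$ onto $\chi$. This annihilates $u(z)+\Re(\zeta\lambda(z))$ and leaves $O(\int_\Omega\phi h)$.
\end{proof}

\section{Regularized Potentials on Rare Events}\label{sec:reg}

Fix $\beta\in(0,1/100)$ and put $T=n^{-\beta}$. Exponents $C$ in $T^{-C}$ and $n^C$ are absolute constants. In this section and the next we consider
\begin{equation}\label{eq:model}
Z=A+W,
\end{equation}
where $W$ has i.i.d.\ complex Gaussian entries of variance $T/n$. The independent matrix $\sqrt nA$ has i.i.d.\ centered entries of variance $1-T+O(n^{-10})$, with a log-Sobolev constant bounded in $n$. Lemma \ref{lem:heat} reduces our upper bounds to this model. Let $\Q$ be the law obtained by conditioning on an event, determined by $Z$, of probability at least $e^{-H}$, where $1\le H\le n^2$.

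\begin{proposition}\label{prop:reg}
There is a probability space carrying $Z\sim\Q$ on which, with probability $1-o(1)$, the following holds. We have $\|Z\|\le n$, and there are potentials $u_{-1}=u_\infty,u_0,\dots,u_J$ with $J\le\log_2n$ and a function $h\ge1$ on $\Omega$ such that each $u_{j-1}$ is linked to $u_j$ with error $h$, and
\begin{equation}\label{eq:h}
|u_J(z)-\Phi(Z-z,1/n)|+\mathcal N(Z-z)\le h(z),\qquad\int_\Omega(h-T^{-C})_+\,dz\le T^{-C}\frac Hn.
\end{equation}
\end{proposition}

We begin with deterministic facts.

\begin{lemma}\label{lem:Psi}
Let $1/n\le s'\le s\le1$ and let all matrices have norm at most $2n$.
\begin{enumerate}
\item[(i)] A perturbation of rank $r$ changes $\Psi_s$, $\Phi(\cdot,1/n)$ and $\mathcal N$ by $O(r\log n)$.
\item[(ii)] If $\eta\ge1/n$ solves $\eta=s\,m(B,\eta)$, it is the maximizer in \eqref{eq:Psi}. If moreover $\|\widehat EG\|\le\frac12$, then
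$|\Psi_s(B+E)-\Psi_s(B)-\Re\Tr G\widehat E|\le\|\widehat EG\|_\HS^2$.
\item[(iii)] If this $\eta$ is at most $2s$, then $|\Psi_s(B)-\Phi(B,1/n)|+\mathcal N(B)\lesssim ns\log n$ and $0\le\Psi_s(B)-\Psi_{s'}(B)\lesssim n(s-s')\log n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) follows from interlacing. In (ii), $R=(B^*B+\eta^2)^{-1}$ has trace $n/s$. By concavity of $\log\det$, for every $\eta'$,
\[
\Phi(B+E,\eta')\le\Phi(B,\eta)+2\Re\Tr RB^*E+\Tr RE^*E+n(\eta'^2-\eta^2)/s.
\]
This gives maximality and the upper bound. For the lower bound keep $\eta$ fixed and expand $\log|\det(1+\widehat EG)|$. The first part of (iii) holds because $x\mapsto x\,m(B,x)$ is increasing and at most $4s$ at $x=\eta$. For the second part, insert $\eta$ into $\Psi_{s'}$ if $s'\ge s/2$, and otherwise use $\Psi_{s'}(B)\ge\Phi(B,1/n)-1$.
\end{proof}

\subsection{The coupling}
Choose $J$ with $a_0:=T/(2^J-1)\in[T^{-30}/n,3T^{-30}/n]$ and put $t_j=(2^{J-j}-1)a_0$. Thus $t_0=T$, $t_J=0$ and $t_{j-1}-t_j=t_j+a_0$. Write $A=W_0$ and $W=W_1+\dots+W_J$, with independent Gaussian summands of entry variance $(t_j+a_0)/n$.

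The conditioned law of $(W_0,\dots,W_J)$ has relative entropy at most $H$. Each $W_j$ satisfies Talagrand's quadratic transport inequality \cite{Tal,OV}. Couple the conditional laws optimally one after another and use the chain rule for entropy. This yields matrices $(W_j,E_j)_{0\le j\le J}$ with the following properties. Each $W_j$ has its original law and is independent of $(W_i,E_i)_{i<j}$. The sequence $(W_j+E_j)_j$ has the conditioned law, and
\[
\E\Big[n\|E_0\|_\HS^2+\sum_{j\ge1}\frac{n\|E_j\|_\HS^2}{t_j+a_0}\Big]\lesssim H.
\]
Put $Z_j=\sum_{i\le j}(W_i+E_i)$ and $Z_{-1}=0$, so that $Z_J\sim\Q$. With probability $1-o(1)$,
\begin{equation}\label{eq:E}
\|E_j\|_\HS^2\le T^{-2}(t_j+a_0)H/n\qquad(0\le j\le J).
\end{equation}

Using independent Brownian bridges, we regard $W_1,\dots,W_J$ as the increments of a complex matrix Brownian motion $\mathcal W$. Its time is $u=T-t$, where $t$ is the remaining variance and decreases from $T$ to $0$. The matrix $E_j$ is revealed at $t=t_j$. The interval between $t_{j-1}$ and $t_j$ is called a \emph{step}.

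Fix a parameter $a\in\{a_0,2a_0,4a_0,\dots\}$ with $a\le T$, and write
\[
s=t+a,\qquad s_j=t_j+a,\qquad\rho=\rho(z)=\sqrt{1-|z|^2},\qquad\mathcal I_z(t)=[\rho s/4,\,4T+2t].
\]
For $z\in\Omega$ we define a process $B_z(t)$. It starts at $W_0-z$ and receives the increments of $\mathcal W$ during the steps. At each time $t_j$, $0\le j\le J$, let $G$ be the resolvent of its current value $B_z^-(t_j)$ at $\eta=\rho s_j/4$, and put
\[
K=(1+|G|^2)^{1/2},\qquad r_j(z)=\|\widehat E_jK\|_\HS^2.
\]
If $r_j(z)>T^{10}na$, the point $z$ is \emph{killed}. Otherwise $B_z$ jumps by a matrix $E_j^z$ with
\begin{equation}\label{eq:trunc}
\|\widehat{E_j^z}K\|\le T,\qquad\|\widehat{E_j^z}K\|_\HS^2\le8r_j(z),\qquad\rank(E_j-E_j^z)\le T^{-4}r_j(z).
\end{equation}
To construct it, note that $K=K_1\oplus K_2$ has spectrum in $[1,n]$. Let $\Pi_p$ and $\Pi_p'$ be the spectral projections of $K_1$ and $K_2$ for $[2^p,2^{p+1})$. Then $\sum_{p,q}4^{p\vee q}\|\Pi_pE_j\Pi_q'\|_\HS^2\le r_j(z)$. Deleting from each of these $O(\log^2n)$ blocks its singular values above $T^22^{-(p\vee q)}$ gives \eqref{eq:trunc}.

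While $z$ is alive, the total removed rank is at most $na$. Moreover, for $\eta\in\mathcal I_z(t_j)$ the resolvent after the jump is $G'=G(1+\widehat{E_j^z}G)^{-1}$, so
\begin{equation}\label{eq:jump}
(1+T)^{-2}|G|^2\le|G'|^2\le(1-T)^{-2}|G|^2,\qquad\|G'-G\|_\HS\lesssim T^5\sqrt{na}/\eta.
\end{equation}

\subsection{The resolvent flow}
A \emph{characteristic} of $B_z$ is a continuous solution of $d\eta=-m(B_z,\eta)\,du$. Let $P_1,P_2$ be the two block projections of $\C^{2n}$, so that
\[
d\widehat{\mathcal W}\,M\,d\widehat{\mathcal W}=\mathcal S[M]\,du,\qquad\mathcal S[M]=\tfrac1n\Tr(MP_2)P_1+\tfrac1n\Tr(MP_1)P_2.
\]
For resolvents $G_1,G_2$ of $B_{z_1},B_{z_2}$ define a $2\times2$ matrix $Y$ and its trace by
\[
Y_{pq}=\tfrac1n\Tr(G_1P_pG_2^*P_q),\qquad S=\Tr Y=\tfrac1n\Tr(\Im G_1\Im G_2)>0.
\]
Let $\Sigma=\left[\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right]$. Since $\mathcal S[G]=im$, It\^o's formula along characteristics gives $dG=-G\,d\widehat{\mathcal W}G$ and
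\begin{equation}\label{eq:ito}
\begin{aligned}
dm&=dN_1,&d(\Phi-n\eta^2/s)&=dN_2-n(m-\eta/s)^2du,\\
dY&=dN_3+Y\Sigma Y\,du,\qquad&d\log S&\le dN_4+2\|Y\|\,du,
\end{aligned}
\end{equation}
with martingales $N_1,\dots,N_4$. For the last relation we used $\Tr(Y\Sigma Y)=(Y_{12}+Y_{21})S$.

Stop the characteristics when $\eta<\rho s/8$ or $m>4$. A step has length $O(s)$, and $\eta$ changes only by a bounded factor during it. The martingale $\int\Tr(M\,d\widehat{\mathcal W})$ has quadratic variation $\lesssim\frac1n\int\|M\|_\HS^2du$. We also have
\[
\|G\|\le\frac1\eta,\qquad\|G\|_\HS^2=\frac{2nm}\eta,\qquad\|G_1(\Im G_2)G_1\|_\HS\le\frac{nS}{\eta_1}.
\]
Therefore, with $\eta_*=\eta_1\wedge\eta_2$, the oscillations of $N_1,\dots,N_4$ over a step are w.o.p.\ at most
\begin{equation}\label{eq:noise}
\frac{T^{-1}}{n\eta},\qquad T^{-1},\qquad\frac{T^{-1}}{n\eta_*^2},\qquad\frac{T^{-1}}{\sqrt{ns}}\le T,
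\end{equation}
respectively. As $|\partial_\eta m|\le m/\eta$, the characteristics, and with them the integrated forms of \eqref{eq:ito}, depend on the starting values with polynomial Lipschitz constants. By a net argument, for fixed $z_1,z_2$ the resulting pathwise estimates hold w.o.p.\ for all characteristics at once.

\begin{lemma}\label{lem:one}
For each $z\in\Omega$, w.o.p.\ the following holds while $z$ is alive:
\begin{equation}\label{eq:m}
|m(B_z(t),\eta)-\rho|\le\sqrt T\qquad\text{for all }\eta\in\mathcal I_z(t),
\end{equation}
\begin{equation}\label{eq:steps}
|\Psi_{s_0}(B_z^-(t_0))-u_\infty(z)|\lesssim na\log n,\qquad|\Psi_{s_j}(B_z^-(t_j))-\Psi_{s_{j-1}}(B_z(t_{j-1}))|\lesssim T^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
For $v=1-T$ and $\eta=\rho T$, the equation in Proposition \ref{prop:AEK} is solved by $m_0=\rho$. The solution is Lipschitz in $(v,\eta)$ in the bulk, so initially $m=\rho+O(T)$ on $\mathcal I_z(T)$. As long as \eqref{eq:m} holds, $m\in[\rho/2,2]$. Hence the characteristic through a point of $\mathcal I_z(t)$ was in $\mathcal I_z(t')$ at all earlier times $t'\ge t$. Along it, $m$ changes by $O(T)$ per step and per jump, by \eqref{eq:noise} and \eqref{eq:jump}. So the error in \eqref{eq:m} is in fact $O(T\log n)$, and \eqref{eq:m} persists by continuity.

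Integrating Proposition \ref{prop:AEK} in $\eta$ gives
\[
\Phi(W_0-z,\eta)=n\log(|z|^2+(\eta+vm_0)^2)-nvm_0^2+O(T^{-1})\qquad(\eta\in\mathcal I_z(T)).
\]
After subtracting $n\eta^2/T$, the main term has maximum $n(|z|^2-1)$, attained at $\eta=\rho T$ when $v=1-T$. With Lemma \ref{lem:Psi}(iii) this gives the first bound in \eqref{eq:steps}.

For the second, \eqref{eq:m} shows that the maximizer of $\Psi_s$ is $(\rho+O(\sqrt T))s$. The upper bound follows from \eqref{eq:ito} along the characteristic that ends at the maximizer. Along the characteristic that starts at the maximizer we have $m-\eta/s=O(T^{-1}/(ns))$, so the drift contributes $O(1)$. This gives the lower bound.
\end{proof}

\subsection{Orthogonality}
The next lemma compares two different matrices, which share their Brownian increments but not their jumps.

\begin{lemma}\label{lem:pair}
For each $z_1,z_2\in\Omega$, w.o.p., at all times $t$ at which both points are alive and for all $\eta_i\in\mathcal I_{z_i}(t)$,
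\[
S\lesssim\frac1{T^2|z_1-z_2|^2+s}.
\]
\end{lemma}

\begin{proof}
Put $\ell=T|z_1-z_2|$ and $b=\eta_1\vee\eta_2$. Follow the two characteristics back to time $T$. By \eqref{eq:m}, $\eta_i(t')\asymp\eta_i+t'-t$. Along them let $\sigma_i=\eta_i/m_i$ and $\sigma=\sqrt{\sigma_1\sigma_2}$.

Use the scalar product $\frac1n\Tr M^*M'$, with norm $\|\cdot\|_2$. The matrices $G_1P_1,G_1P_2$ are orthogonal with squared length $1/\sigma_1$. Likewise $P_1G_2,P_2G_2$ are orthogonal with squared length $1/\sigma_2$. Their mutual scalar products are the entries of $Y$. Hence $\|Y\|=\cos\vartheta/\sigma$, where $\vartheta$ is the smallest angle between the two planes they span. We track the separation
\[
\omega=\min\big(\|Y\|^{-1}-\sigma,\ \sigma/T\big)=\sigma\min(\sec\vartheta-1,\ 1/T)
\]
for $t'\ge t+b$. In this range $\eta_1\asymp\eta_2\asymp\sigma\asymp t'-t$.

\emph{Initial value.} Let $D_x=x_1P_1+x_2P_2$. W.o.p.\ $\|W_0\|\lesssim1$ and $\|\alpha W_0-\alpha'\|_2\gtrsim|\alpha|+|\alpha'|$ for all scalars $\alpha,\alpha'$. The upper right block of $D_xG_2^{-1}-G_1^{-1}D_y$ is $(x_1-y_2)W_0-(x_1z_2-y_2z_1)$, whose norm is $\gtrsim|x_1||z_1-z_2|$. The lower left block is treated in the same way. Thus $\|G_1D_x-D_yG_2\|_2\gtrsim|x||z_1-z_2|$. As $\|G_1D_x\|_2\asymp|x|T^{-1/2}$, we get $\sin\vartheta\gtrsim\sqrt T|z_1-z_2|$ and $\omega\gtrsim\ell^2$.

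\emph{Steps.} Let $u$ be the time since the beginning of a step. By \eqref{eq:noise}, $\sigma_i(u)=\sigma_i(0)-u+O(T^{-1}/n)$, and hence $\sigma(u)\le\sigma(0)-u+O(T^{-1}/n)$. The solution of $\tilde Y'=\tilde Y\Sigma\tilde Y$ with $\tilde Y(0)=Y(0)$ satisfies
\[
\|\tilde Y(u)\|^{-1}\ge\|Y(0)\|^{-1}-u\ge\sigma(0)-u\gtrsim\sigma.
\]
By Gronwall's inequality, $\|Y-\tilde Y\|\lesssim T^{-1}/(n\sigma^2)$. As a function of $\|Y\|$, $\omega$ has Lipschitz constant $O(\sigma^2/T^2)$. Therefore
\[
\omega(u)\ge\min(\omega(0),\sigma(u)/T)-O(T^{-3}/n).
\]

\emph{Jumps.} By \eqref{eq:jump}, the relative change of each $G_i$ in $\|\cdot\|_2$ is $O(T^5\sqrt{a/\sigma})$. The same bound holds for the changes of $\vartheta$ and $\log\sigma$. The function $\sqrt{\min(\sec\vartheta-1,1/T)}$ is bounded by $T^{-1/2}$ and has Lipschitz constant $O(T^{-3/2})$. So $\sqrt\omega$ changes by $O(T^3\sqrt a)$.

Summing over the $O(\log n)$ steps and jumps, we find $\sqrt\omega\ge c\min(\ell,\sqrt{\sigma/T})-\sqrt a$. Since $\sigma\gtrsim a$, this gives
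\[
\|Y(t')\|\le\frac1{\omega+\sigma}\lesssim\frac1{\ell^2+t'-t}+\frac T{t'-t}\qquad(t'\ge t+b).
\]
For $t'\le t+b$ we use $\|Y\|\le1/\sigma\lesssim(b(t'-t))^{-1/2}$. With $t_*=\min(T,t+b+\ell^2)$ it follows that $\int_t^{t_*}\|Y\|\,dt'\lesssim1$. Also $S(t_*)\le2/\sigma(t_*)\lesssim1/(b+\ell^2)$. The last relation in \eqref{eq:ito}, together with \eqref{eq:jump}, now gives $S(t)\lesssim S(t_*)$.
\end{proof}

Let $G_z$ be the resolvent of $B_z(t)$ at $\eta=\rho(z)s$, and define the positive matrix
\[
\mathcal A(t)=1+\int_{\{z\text{ alive}\}}\Im G_z\,dz.
\]
Each $\Im G_z$ may have norm of order $1/s$. The next lemma shows that they do not pile up.

\begin{lemma}\label{lem:frame}
Just before each jump, $\E\|\mathcal A\|\le T^{-4}$.
\end{lemma}

\begin{proof}
Summing over the $\eta=2^i\rho s\le4T$, $i\ge0$, we have $|G_z|\lesssim T^{-1}+\sum_\eta\Im G_z(\eta)$. So Lemma \ref{lem:pair} gives
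\[
\Gamma(z,z'):=\tfrac1n\Tr|G_z||G_{z'}|\lesssim\frac{\log^2n}{T^2|z-z'|^2+s}+T^{-2},\qquad\text{hence}\quad\int\Gamma(z,z')\,dz'\le T^{-3}.
\]
The points and pairs for which Lemma \ref{lem:one} or \ref{lem:pair} fails form sets of expected measure $O(n^{-Q})$ for every $Q$. All integrands below are polynomially bounded and $\mathcal A\ge1$, so these sets contribute $o(1)$ in expectation. We omit them.

During a step, $dG_z=-G_z\,d\widehat{\mathcal W}G_z+(m-\rho)\partial_\eta G_z\,du$. Since $\pm\partial_\eta\Im G\le\Im G/\eta$, the drift of $\mathcal A$ is at most $C\sqrt T\mathcal A/s$. Its martingale part is $-\Im d\mathcal M$, where $d\mathcal M=\int G_z\,d\widehat{\mathcal W}G_z\,dz$. As $|G_z|$ commutes with $P_1$ and $P_2$, we have $\|\mathcal S[G_zG_{z'}^*]\|\le\Gamma(z,z')$. The Schur test gives
\[
d\mathcal M\,d\mathcal M^*=\iint G_z\,\mathcal S[G_zG_{z'}^*]\,G_{z'}^*\,dz\,dz'\,du\le T^{-3}\int|G_z|^2dz\,du\lesssim\frac{T^{-3}}s\mathcal A\,du.
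\]
The same bound holds for $d\mathcal M^*d\mathcal M$, and hence for $(d\mathcal A)^2$.

Let $p=\lceil\log n\rceil$ and $y=(\Tr\mathcal A^p)^{1/p}\asymp\|\mathcal A\|$. For Hermitian $M$ we have $\Tr(\mathcal A^qM\mathcal A^{p-2-q}M)\le\Tr(\mathcal A^{p-2}M^2)$. By It\^o's formula and the concavity of $x^{1/p}$, the drift of $y$ is at most $C(pT^{-3}+\sqrt T\,y)/s$. A jump multiplies $y$ by at most $(1-T)^{-2}$, and killing decreases it. Since $y\lesssim T^{-1}$ initially and $\int du/s\lesssim\log n$, Gronwall's inequality gives $\E y\lesssim T^{-3}\log^2n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
With probability $1-o(1)$ the following hold for all $j$ and $a$. The bound \eqref{eq:E} is valid, $\|\mathcal A\|\le T^{-5}$ before each jump, all matrices below have norm at most $n$, and Lemma \ref{lem:one} fails only on a set of measure at most $n^{-10}$.

Since $K^2\le1+16|G_z|^2$, integration over the points alive before the $j$-th jump gives
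\[
\int r_j(z)\,dz\lesssim\frac{\|\mathcal A\|}{s_j}\|E_j\|_\HS^2\le T^{-7}\frac Hn.
\]
Call $z$ \emph{$a$-good} if it is never killed and satisfies Lemma \ref{lem:one} for the parameter $a$. By Markov's inequality,
\begin{equation}\label{eq:weak}
|\{z\in\Omega:z\text{ is not $a$-good}\}|\le T^{-18}\frac H{n^2a}.
\end{equation}

Put $\Theta_j(\zeta,z)=\Psi_{t_j+a_0}(Z_{j-1}+W_j+\zeta E_j-z)$ and $u_j=\Theta_j(1,\cdot)$. These functions do not depend on $a$. Let $z$ be $a$-good and $|\zeta|\le1$. The argument of $\Psi$ differs from $B_z^-(t_j)+\zeta E_j^z$ by a matrix of rank at most $na$. The latter matrix satisfies \eqref{eq:m} with $2\sqrt T$ in place of $\sqrt T$. Parts (i), (iii) and (ii) of Lemma \ref{lem:Psi} give
\begin{align*}
\Theta_j(\zeta,z)&=\Psi_{s_j}(B_z^-(t_j)+\zeta E_j^z)+O(na\log n)\\
&=\Psi_{s_j}(B_z^-(t_j))+\Re(\zeta\lambda_j(z))+O(na\log n).
\end{align*}
By \eqref{eq:steps} and the first line for $j-1$, the first term on the right is $u_{j-1}(z)+O(na\log n)$. Since $s_J=a$, parts (i) and (iii) also bound the left side of the first inequality in \eqref{eq:h} by $O(na\log n)$.

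We may therefore take $h(z)=Cna(z)\log n$, where $a(z)$ is the least $a$ for which $z$ is $a$-good. If there is none, the trivial choice $h(z)=Cn\log n$ works. Summing \eqref{eq:weak} over the $O(\log n)$ values of $a$ proves the integral bound in \eqref{eq:h}.
\end{proof}

\section{The Energy of the Small Singular Values}\label{sec:small}

\begin{proposition}\label{prop:small}
With $\Q$-probability $1-o(1)$, if $\|Z\|\le n$, there is a function $d$ such that for a.e.\ $z$
\[
\big|\log|\det(Z-z)|^2+2d(z)-\Phi(Z-z,1/n)\big|\lesssim(1+\mathcal N(Z-z))\log n,
\]
and for all $f\in C_c^\infty(\C)$
\[
\Big|\int d\,\Delta f\Big|\le\sqrt{H/T}\,\|\nabla f\|_{L^2}+n^{-2}\|\nabla f\|_{L^\infty}.
\]
\end{proposition}

We reveal $Z$ through a growing sequence of random minors. Let $U,V$ be Haar unitaries, independent of each other and of $Z$. Let $U_k$ consist of the first $k$ rows of $U$, and $V_k$ of the first $k$ columns of $V$. Almost surely the polynomial $\det(U_k(Z-z)V_k)$ has $k$ simple zeros $w_i$. Choose right null vectors $x_i\in\C^k$ of unit length, and left null vectors $l_i$ with $l_i^*U_kV_kx_j=\delta_{ij}$. For $k<n$ let $\xi_i$ be the modulus of the $(k+1)$-st coordinate of $U(Z-w_i)V_kx_i$. The dependence on $k$ is suppressed, and all sums over $i$ are restricted to $|w_i|\le2n$.

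For $k=n$ the $w_i$ are the eigenvalues of $Z$, and $\varkappa_i=\|l_i\|$ are their condition numbers.

\begin{lemma}\label{lem:minor}
We have
\[
\E_\Q\sum_{k<n}\sum_i\log_+\frac{n^{-20}}{\xi_i}\lesssim H,\qquad\E_\Q\sum_i\log_+(n^{-20}\varkappa_i)\lesssim H.
\]
\end{lemma}

\begin{proof}
For a set $I$ of indices, let $\vol(x_I)$ be the square root of the Gram determinant of $(x_i)_{i\in I}$. Biorthogonality and $\|U_kV_k\|\le1$ imply
\begin{equation}\label{eq:biorth}
\vol(x_I)\vol(l_I)\ge1.
\end{equation}
Let $x_i(k)$ be the last coordinate of $x_i$. Summing over all $I$, including the empty set, define
\[
F_k=\sum_In^{-10|I|}\vol(x_I)\prod_{i\in I}\xi_i^{-1},\qquad F_k'=\sum_In^{-10|I|}\vol(l_I)^2\prod_{i\in I}|x_i(k)|^2.
\]

Work first under the unconditioned law and fix $A,U,V$. The entries of $UZV$ are then independent Gaussians of variance $T/n\ge n^{-2}$. Let $\mathcal F_k$ be generated by the upper left $k\times k$ minor. The $\xi_i$ are moduli of affine functions of the next row, with linear parts $x_i$. Gram--Schmidt orthogonalization gives $\E[\prod_I\xi_i^{-1}\mid\mathcal F_k]\le(2n)^{|I|}/\vol(x_I)$. Hence $\E[F_k\mid\mathcal F_k]\le1+n^{-2}$.

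Next fix all of the $k\times k$ minor except its last column $c$. First order perturbation theory gives $dw_i=x_i(k)\,l_i^*dc$. So $\vol(l_I)^2\prod_I|x_i(k)|^2$ is the normal Jacobian of the locally defined map $c\mapsto(w_i)_{i\in I}$. The determinant is affine in $c$. Thus the regular points at which $q$ prescribed numbers are zeros lie in an affine subspace of complex codimension $q$. The density of $c$ has integral at most $(n^2/\pi)^q$ over such a subspace. By the coarea formula, the Jacobians with $|I|=q$ have expected sum at most $(4\pi n^2)^q(n^2/\pi)^q$. Hence $\E[F_k'\mid\mathcal F_{k-1}]\le1+n^{-2}$.

It follows that $\E\prod_kF_k\le2$ and $\E\prod_kF_k'\le2$. Since $d\Q/d\P\le e^H$, Jensen's inequality gives
\begin{equation}\label{eq:F}
\E_\Q\sum_k\log F_k\le H+1,\qquad\E_\Q\sum_k\log F_k'\le H+1.
\end{equation}
All terms are nonnegative.

A uniform unit vector $x\in\C^k$ satisfies $\E\log_+(\eps/|x(k)|)\le k\eps^2$. Replacing $V_k$ by $V_kO$ with $O$ unitary preserves the $w_i$ and rotates the $x_i$. So $\gamma_k=\sum_i\log_+(n^{-5}/|x_i(k)|)$ has $\Q$-expectation at most $n^{-8}$. For every $I$,
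\begin{equation}\label{eq:vol}
\log\big(n^{-10|I|}\vol(l_I)\big)\le\tfrac12\log F_k'+\gamma_k.
\end{equation}
For $I=\{i:\xi_i<n^{-20}\}$, \eqref{eq:biorth} gives $\prod_I(n^{-20}/\xi_i)\le F_k\,n^{-10|I|}\vol(l_I)$. Together with \eqref{eq:F} and \eqref{eq:vol}, this proves the first claim.

For the second, take $k=n$ and apply \eqref{eq:vol} also to $Z^*$. For $Z^*$ the vectors $\varkappa_ix_i$ play the role of the $l_i$. By \eqref{eq:biorth}, $\prod_I\varkappa_i\le\vol(l_I)\vol((\varkappa_ix_i)_{i\in I})$. Now choose $I=\{i:\varkappa_i>n^{20}\}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Fix $Z$ with simple spectrum and $\|Z\|\le n$. Let $\sigma_1(z)\ge\dots\ge\sigma_n(z)$ be the singular values of $B=Z-z$. Put $\delta=n^{-L}$ with a large absolute constant $L$.

\emph{Step 1: a concave chain of subharmonic functions.} Let $\psi_k(z)=\E_V\log\vol(BV_k)$ and $\psi_0=0$. These functions are subharmonic. For $k<n$ they are continuous, because $\sigma_{n-1}>0$. If $v_j$ denote the columns of $V$, then
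\[
\psi_k-\psi_{k-1}=\E_V\log\dist\big(Bv_k,\operatorname{span}(Bv_1,\dots,Bv_{k-1})\big).
\]
By exchangeability this is nonincreasing in $k$. We claim that
\begin{equation}\label{eq:lyap}
\psi_k-\psi_{k-1}=\log\sigma_k+O(\log n).
\end{equation}
The distance is at least $\sigma_{\min}(BV_k)$. This is at least $\sigma_k$ times the least singular value of a $k\times k$ corner of a Haar unitary. The logarithm of the latter has mean $\ge-C\log n$, by comparison with a Gaussian matrix. The distance is at most $\sigma_{\min}(BV_k)/|x(k)|\le\sigma_k/|x(k)|$, where the minimizing unit vector $x$ is uniformly distributed. This proves \eqref{eq:lyap}.

For $1\le k<n$ define
\[
d_k=(\log\delta-\psi_k+\psi_{k-1})_+,\qquad d'=\sum_{k<n}d_k,
\]
which are continuous with support in $B_{2n}(0)$. For $0\le k<n$, concavity in $k$ gives
\[
\tilde\psi_k:=\psi_{n-1}+\sum_{k<j<n}d_j=\max_{k\le j<n}\big(\psi_j+(n-1-j)\log\delta\big).
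\]
So $\tilde\psi_k$ is subharmonic, and $\tilde\psi_k-\psi_k$ is constant on the open set $\{d_k>0\}$. Continuous subharmonic functions lie in $H^1_{\mathrm{loc}}$, so we may integrate by parts:
\begin{equation}\label{eq:energy}
\begin{aligned}
\|\nabla d'\|_{L^2}^2&=\int d'\,\Delta(\tilde\psi_{n-1}-\tilde\psi_0)\le\int d'\,\Delta(\tilde\psi_{n-1}+\tilde\psi_0)\\
&=\sum_k\int d_k\,\Delta(\tilde\psi_k+\tilde\psi_{k-1})\le2\sum_k\int d_k\,\Delta\psi_k.
\end{aligned}
\end{equation}
The second equality uses the symmetry of $\int d_j\Delta d_k$. The last inequality uses $\int d_k\Delta d_k\le0$.

\emph{Step 2: passing to minors.} Fix also $V$. Almost surely $(Z-z)V_k$ has full rank for all $z$ and all $k<n$. Since $\E_U\log|\det(U_kBV_k)|-\log\vol(BV_k)$ is constant,
\[
\int d_k\,\Delta\psi_k=2\pi\,\E_{U,V}\sum_id_k(w_i).
\]
Let $y_i$ be the unit vector in the direction $(Z-w_i)V_kx_i$. We need its law given $w_i=z$. Replace $U_k$ by a Gaussian matrix $\mathcal G$, whose kernel has the same law, and apply the Kac--Rice formula. Let $\Pi$ be the projection onto the range of $BV_k$. Given that $\mathcal G$ is singular on this range, its unit null vector $y$ is uniform and independent of its singular values. Average the squared derivative of the determinant over the independent matrix $\mathcal G(1-\Pi)$. This produces a weight proportional to $\|(1-\Pi)V_k(BV_k)^+y\|^2$, a nonnegative quadratic form in $y$. Hence the law of $y_i$ given $w_i=z$ has density at most $k$ on the unit sphere of the range.

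Let $y_*$ be a left singular vector for the least singular value of $(Z-w_i)V_k$. Then
\[
\xi_i\le\|(Z-w_i)V_kx_i\|\le\sigma_k(w_i)/|\langle y_i,y_*\rangle|.
\]
By \eqref{eq:lyap}, for $L$ large,
\[
d_k(w_i)\le\log_+\frac{n^{-20}}{\xi_i}+\log_+\frac{n^{-5}}{|\langle y_i,y_*\rangle|}.
\]
The last terms have expected sum at most $n^{-6}$ over all $i$ and $k$. So \eqref{eq:energy} and Lemma \ref{lem:minor} give $\E_\Q[\|\nabla d'\|_{L^2}^2;\,\|Z\|\le n]\lesssim H$.

\emph{Step 3: the least singular value.} For unit vectors $x,y$ write
\[
g(z)=\delta\,x^*(Z-z)^{-1}y=\sum_i\frac{c_i}{z-w_i},\qquad|c_i|\le\delta\varkappa_i.
\]
Let $d''$ be the average of $\log_+|g|$ over independent uniform $x,y$. Then $d''=\log_+(\delta/\sigma_n)+O(\log n)$. Put $\mathcal O=\bigcup_iB_{n^{-5}}(w_i)$. As $g$ has at most $2n$ zeros and poles, $\int_{\mathcal O}|\nabla\log_+|g||\lesssim n^{-3}$.

For $j\ge0$ split $g=g_1+g_2$, where $g_1$ collects the $q_j$ terms with $|c_i|>2^jn^{-7}$. Outside $\mathcal O$ we have $|g_2|\le2^j/n$, and $\int_{\mathcal O^c}|g_2'|^2\lesssim4^j$. The set $\{2^j\le|g|<2^{j+1}\}\setminus\mathcal O$ is empty if $q_j=0$. Otherwise $g_1$ maps it at most $q_j$-to-one into a disc of radius $3\cdot2^j$, so $\int|g_1'|^2\lesssim4^jq_j$ over this set. Therefore
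\[
\int_{\mathcal O^c}|\nabla\log_+|g||^2\lesssim\sum_jq_j\lesssim\sum_i\log_+(2n^7\delta\varkappa_i),
\]
and Lemma \ref{lem:minor} bounds the $\Q$-expectation of the right side by $O(H)$.

Take $d=d'+d''$. The second assertion follows from Markov's inequality. By \eqref{eq:lyap},
\[
\log|\det B|+d=\sum_k\log\max(\sigma_k,\delta)+O\big((1+\mathcal N(B))\log n\big).
\]
The sum equals $\frac12\Phi(B,1/n)+O(\mathcal N(B)\log n)$, which gives the first assertion.
\end{proof}

\section{Proofs of the Deviation Inequalities}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $H\le n^{2-\eps}$, since otherwise the claim is trivial. By Lemma \ref{lem:heat}, replacing $H$ by $3H$, it suffices to treat the model \eqref{eq:model}. We take $\beta$ small compared with $\eps$.

Let $D$ or $D^c$ be contained in $B_{1-\kappa}(0)$, and put $\tau_1=r/(20\log n)$. Let $g$ be a mollification at scale $\tau_1$ of
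\[
\max\big(5\log n-\dist(\cdot,D)/\tau_1,\ -5\log n\big).
\]
With $F(x)=1/(1+e^{-x})$, define $f_x=F(g+x)$ for $x\in[0,2]$ and $\phi=F'(g)$. The pairs $(f_x,\phi)$ are $\tau$-admissible for some $\tau\asymp\tau_1$. Moreover
\begin{equation}\label{eq:logistic}
f_{x+y}\ge f_x+cy\phi\quad(y\ge0),\qquad\mathbf 1_D\le f_0+Cn^{-5},\qquad f_2\le\mathbf 1_{D^{+r}}+Cn^{-5}.
\end{equation}
It is thus enough to show that, with probability at least $1-e^{-H}$, all such $D$ and $r$ satisfy
\begin{equation}\label{eq:goal}
n\mu_n(f_0)\le n\mu_\infty(f_2)+T^{-C}\frac H{n\tau^2}.
\end{equation}
The lower bound in the theorem is the upper bound for the complement.

Suppose that the open set of matrices violating \eqref{eq:goal} has probability greater than $e^{-H}$, and let $\Q$ be the law conditioned on it. Some matrix in this set then satisfies the conclusions of Propositions \ref{prop:reg} and \ref{prop:small}. We show that it satisfies \eqref{eq:goal}, which is a contradiction.

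By \eqref{eq:h}, $\mathsf e\le T^{-C}\tau^{-2}(\mu_\infty(\phi)+H/n)$. Let $\nu_j$ be the measure of $u_j$. Theorem \ref{thm:smooth} and \eqref{eq:logistic} give, for $x\in[0,1]$,
\[
\nu_j(f_x)\le\nu_{j-1}(f_x)+\frac c{J+1}\nu_{j-1}(\phi)+CJ\mathsf e\le\nu_{j-1}(f_{x+1/(J+1)})+CJ\mathsf e.
\]
Iterating, $\nu_J(f_0)\le n\mu_\infty(f_1)+CJ^2\mathsf e$. Next, $\|\nabla f_0\|_{L^2}^2\lesssim\tau^{-2}\mu_\infty(\phi)$. So Proposition \ref{prop:small} and \eqref{eq:h} give
\[
|n\mu_n(f_0)-\nu_J(f_0)|\lesssim\mathsf e\log n+\frac1\tau\sqrt{\frac HT\mu_\infty(\phi)}+\frac1{n^2\tau}.
\]
For small $\beta$ we have $T^{-C}\tau^{-2}=o(n)$. Hence all errors together are at most $cn\mu_\infty(\phi)+T^{-C}H/(n\tau^2)$. Since $f_1+c\phi\le f_2$, we obtain \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
We argue in the same way, with $H=3n^{2-\eps}t^2\ge n$ and $\tau=\sqrt H/n$. Mollifying a test function at scale $\tau$ changes it by at most $\tau$. The mollified function $f$ forms a $\tau$-admissible pair with the constant $\phi=C\tau$. Then $\nu_j(\phi)\lesssim n\tau$ and $\mathsf e\le T^{-C}n\tau$. Theorem \ref{thm:smooth} and Proposition \ref{prop:small} give $|\mu_n(f)-\mu_\infty(f)|\le T^{-C}\tau$. For small $\beta$ it follows that $W_n^\circ<t$.
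\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:JLM}]
Put $\varrho=R/\sqrt n$.

\emph{Upper bounds on the probabilities.} Define $r$ by $n(\varrho+r)^2=R^2+M/2$. Then $n(\varrho-r)_+^2\ge R^2-M/2$ and $nr^2\asymp M^2/(R^2+M)\gtrsim n^\eps$. Apply Theorem \ref{thm:main} with $\eps/4$ in place of $\eps$ and with $H=n^{-\eps}M^3/(R^2+M)$. For the hole, take $r=\min(\varrho,\kappa)/2$ and $H=n^{-\eps}R^4$.

\emph{Lower bound for an excess.} Define $\tau$ by $n(\varrho+\tau/2)^2=R^2+2M$, so that
\[
n\tau(\varrho+\tau)\asymp M,\qquad n\tau^2\asymp M^2/(R^2+M).
\]
Apply Theorem \ref{thm:main}, with a smaller $\kappa$ and with $H$ a small power of $n$. It shows that w.o.p.\ $B_{\varrho+\tau}(z_0)$ contains at least $R^2+M$ eigenvalues, and that $\mu_n(B_r(z))\lesssim r^2$ for all $z\in\Omega$ and $r\ge\tau$.

Let $\theta$ be the radial map around $z_0$ that sends the intervals of radii $[(\varrho-\tau)_+,\varrho+\tau]$ and $[\varrho+\tau,\varrho+2\tau]$ linearly onto $[(\varrho-\tau)_+,\varrho]$ and $[\varrho,\varrho+2\tau]$, and is the identity elsewhere. It maps a typical configuration to one with at least $R^2+M$ points in $B$. It is $2$-Lipschitz and its inverse is $n$-Lipschitz. In the notation of Lemma \ref{lem:transport},
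\[
\Re\zeta_{ij}-\log|1+\zeta_{ij}|\lesssim\min\Big(1,\frac{\tau^2}{|\lambda_i-\lambda_j|^2}\Big)\log n.
\]
This term vanishes unless one of the two points is moved. W.o.p.\ only $O(M)$ points are moved, each by at most $\tau$. On the exceptional event all terms are polynomially bounded. Summing over dyadic distances gives $\mathcal K\lesssim Mn\tau^2\log^2n$, as required.

\emph{Lower bound for the hole.} W.o.p.\ $\mu_n(B_r(z_0))\lesssim r^2$ for all $r\ge\varrho$. For $z_1\in B_\varrho(z_0)$, let $\theta$ be radial around $z_1$, sending $[0,n^{-3}]$ and $[n^{-3},4\varrho]$ linearly onto $[0,2\varrho]$ and $[2\varrho,4\varrho]$, and equal to the identity elsewhere. If $B_{n^{-3}}(z_1)$ contains no eigenvalue, the image configuration avoids $B$.

The inverse of $\theta$ is $2$-Lipschitz, so the pair terms are $\lesssim\min(|\zeta_{ij}|,|\zeta_{ij}|^2)$. Both $|\zeta_{ij}|$ and the Jacobian term at $\lambda_j$ are $\lesssim\varrho/|\lambda_j-z_1|$. Only $O(R^2)$ points are moved. Hence
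\[
\mathcal K\lesssim R^4+R^2\,\E\sum_j\min\Big(\frac\varrho{|\lambda_j-z_1|},\frac{\varrho^2}{|\lambda_j-z_1|^2}\Big).
\]
The average of this over $z_1$ is $O(R^4\log n)$. The average probability that $B_{n^{-3}}(z_1)$ contains an eigenvalue is $o(1)$. Choose $z_1$ for which both bounds hold up to a constant factor, and apply Lemma \ref{lem:transport}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kolm}]
For the upper bound apply Theorem \ref{thm:main} with $\eps/2$, $r=t/10$ and $H=n^{2-\eps}t^3$. For the lower bound apply Theorem \ref{thm:JLM} to $B=B_{1-\kappa}(0)$ and $M=nt$.
\end{proof}

\appendix
\section{Appendix}

The first lemma is a version of the reverse heat flow of \cite{EPRSY}.

\begin{lemma}\label{lem:heat}
Assume (S). There is a matrix $Z$ as in \eqref{eq:model} such that $\P(X/\sqrt n\in\mathcal E)^2\le e\,\P(Z\in\mathcal E)$ for every Borel set $\mathcal E$.
\end{lemma}

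\begin{proof}
Let $p=e^{-V}$ and $\mathcal L=\Delta/4$. Then $|\nabla^jp|\lesssim_j(1+|x|)^jp$, and $p$ has sub-Gaussian tails. Let $\chi$ be a smooth cutoff equal to $1$ for $|x|\le T^{-1/4}$ and to $0$ for $|x|\ge2T^{-1/4}$. With $k=\lceil3/\beta\rceil$ put
\[
\tilde p=p+\sum_{j=1}^k\frac{(-T\mathcal L)^j}{j!}(\chi p).
\]
Then $\tilde p/p=1+O(\sqrt T)$. So $\tilde p$ is a centered probability density of variance $1-T\int\chi p$, and its log-Sobolev constant is bounded by the Holley--Stroock lemma. We give $\sqrt nA$ this entry density. The entries of $\sqrt nZ$ then have density $q=e^{T\mathcal L}\tilde p$.

Taylor's formula and the $L^1$ contractivity of the heat flow give $\|q-p\|_{L^1}\lesssim T^{k+1}$. Jensen's inequality and the bound on $\nabla^2V$ give $q\ge\frac12e^{T\mathcal L}p\gtrsim p$. Therefore
\[
\int p^2/q=1+\int(p-q)^2/q\le1+C\|q-p\|_{L^1}\le1+n^{-2}.
\]
Take the product over the $n^2$ entries and apply Cauchy--Schwarz.
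\end{proof}

The second lemma adapts the change of variables familiar from Coulomb gases. It needs only a convexity property of the eigenvalue density.

\begin{lemma}\label{lem:transport}
Assume (S). Let $\theta=\mathrm{id}+w$ be a bi-Lipschitz map of $\C$ with $w$ compactly supported. Put $\zeta_{ij}=(w(\lambda_i)-w(\lambda_j))/(\lambda_i-\lambda_j)$ and
\[
\mathcal K=\E\Big[Cn\sum_i|w(\lambda_i)|^2+\sum_{i\ne j}\big(\Re\zeta_{ij}-\log|1+\zeta_{ij}|\big)+\sum_i(\operatorname{div}w-\log\det D\theta)(\lambda_i)\Big].
\]
If a set of eigenvalue configurations has probability at least $\frac12$, its image under $\theta$ has probability at least $e^{-2\mathcal K-2}$.
\end{lemma}

\begin{proof}
Let $P$ be the density of $X/\sqrt n$. By the Schur decomposition, the eigenvalues have density
\[
p(\lambda)=e^{\Xi(\lambda)}\prod_{i\ne j}|\lambda_i-\lambda_j|,\qquad e^{\Xi(\lambda)}=c_n\iint P\big(U(\operatorname{diag}\lambda+N)U^*\big)\,dN\,dU,
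\]
where $U$ is unitary and $N$ is strictly upper triangular. Since $\nabla^2\log P\ge-Cn$, and integrals of log-convex functions are log-convex, $\Xi+Cn|\lambda|^2$ is convex. Thus
\[
\Xi(\lambda)-\Xi(\theta\lambda)\le-\nabla\Xi\cdot w+Cn\sum_i|w(\lambda_i)|^2.
\]
Integration by parts gives $\E[\nabla\Xi\cdot w+\sum_{i\ne j}\Re\zeta_{ij}+\sum_i\operatorname{div}w(\lambda_i)]=0$. The relative entropy of $\theta_*p$ with respect to $p$ equals
\[
\E\Big[\log p(\lambda)-\log p(\theta\lambda)-\sum_i\log\det D\theta(\lambda_i)\Big],
\]
so it is at most $\mathcal K$. If $\theta_*p(\mathcal E)\ge\frac12$, the entropy inequality gives $\frac12\log(1/p(\mathcal E))\le\mathcal K+\log2$.
\end{proof}

\end{document}
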